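\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thm}{Theorem}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
\def\mcD{\mathcal{D}}
\def\mcE{\mathcal{E}}
\def\mcF{\mathcal{F}}
\def\mcG{\mathcal{G}}
\def\mcJ{\mathcal{J}}
\def\mcU{\mathcal{U}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Diffusions on the Julia sets of Collet-Eckmann maps]{Existence and uniqueness of diffusions on the Julia sets of Collet-Eckmann maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct balanced resistance forms on Julia sets without assuming finite ramification or any finiteness of the critical orbits. For every topological Collet-Eckmann rational map whose Julia set is connected and is not the sphere, such a form exists on an almost one-to-one monotone quotient of the Julia set. If the map has no non-trivial proper preserved relation, the form lives on the Julia set itself and is unique. We apply this to the family $z^n+\lambda/z^m$, including maps with a dense critical orbit.
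\end{abstract}
\maketitle

\section{Introduction}
The first diffusions on fractals were built on the Sierpinski gasket \cite{BP,G,Ku} and the Sierpinski carpet \cite{BB,KZ}. They are described by Dirichlet forms that reproduce themselves under the similarities of the space. Whether a given fractal has such a form, and whether it has only one, are the two basic questions of the subject. For finitely ramified sets they reduce to a finite dimensional fixed point problem \cite{Ki1,Li}, which Sabot \cite{Sa} analyzed by means of \textit{preserved relations}. For infinitely ramified sets the known answers rely on reflection symmetries and on a bounded number of local shapes \cite{BBKT,CCQ,CQ,Ki3}.

Julia sets are a natural test for this theory. Invariant forms have been found for several polynomials \cite{ADS,FS,RT,SST} and for a gasket-like rational Julia set \cite{HQS}. Cao, Ha\ss ler, Qiu, Sandine and Strichartz \cite{CHQSS} proved existence and uniqueness for all Misiurewicz-Sierpinski maps in the family
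\[R_\lambda(z)=z^n+\frac{\lambda}{z^m},\qquad n\geq 2,\ m\geq 1.\]
In all of these works the critical orbits are finite and the Julia set is finitely ramified. Such maps are exceptional. In a one-parameter algebraic family, the bifurcation measure is carried instead by parameters at which the derivative along the critical orbit grows exponentially \cite{DGV,GS,Sm}. The critical point may then be recurrent, and small pieces of the Julia set cover large ones with unbounded degree.

This paper treats these maps. Let $f$ be a rational map of degree $d\geq 2$ with Julia set $K$. It is a \textit{topological Collet-Eckmann map} (\textit{TCE map}) if there are $r_0>0$, $C>0$ and $\theta>1$ such that
\begin{equation}\label{tce}
\diam W\leq C\theta^{-k}\quad\text{for every component $W$ of }f^{-k}(B(z,r_0)),\ z\in K,\ k\geq0.
\end{equation}
This class contains all hyperbolic, postcritically finite, semi-hyperbolic and Collet-Eckmann maps \cite{PRS,PR}.

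In general $f$ has no continuous inverse branches on $K$, so we sort values instead. For $u\in C(K)$ and $y\in K$, let $u^{(1)}(y)\leq\dots\leq u^{(d)}(y)$ be the values of $u$ on $f^{-1}(y)$, listed with multiplicity. Each $u^{(i)}$ is continuous. We call $\mcE:C(K)\to[0,\infty]$ a \textit{balanced form} with \textit{factor} $\eta>1$ if the following hold.
\vspace{0.15cm}

(B1). $\mcE$ is a lower semicontinuous quadratic form that vanishes on constants, and its domain $\mcF=\{\mcE<\infty\}$ contains a non-constant function.

(B2). The set $\{\mcE\leq 1\}$ is equicontinuous.

(B3). $\mcE(u+v)=\mcE(u)+\mcE(v)$ whenever $u,v\in C(K)$ and $uv=0$.

(B4). $\mcE(u)=\eta\sum_{i=1}^d\mcE(u^{(i)})$ for all $u\in C(K)$.
\vspace{0.15cm}

\noindent Write $x\mcJ_\mcE y$ if $u(x)=u(y)$ for all $u\in\mcF$. When $K$ is connected, (B1)--(B3) make $\mcE$ a strongly local resistance form \cite{Ki2} on $K/\mcJ_\mcE$ whose resistance metric gives the quotient topology. It therefore defines a diffusion there. We call $\mcE$ \textit{non-degenerate} if $\mcF$ separates the points of $K$. Sorting does not change the total energy of finitely many functions in $\mcF$. So if inverse branches $F_i$ exist and $u\circ F_i\in\mcF$, then (B4) is the identity $\mcE(u)=\eta\sum_i\mcE(u\circ F_i)$ of \cite{CHQSS}.

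Fix a finite group $\mcG$ of M\"obius maps, possibly trivial, such that for each $g\in\mcG$ there is $g'\in\mcG$ with $f\circ g=g'\circ f$. A \textit{preserved relation} is a closed equivalence relation on $K$ with connected classes, such that every component of the preimage of a class is a class. It is a \textit{preserved $\mcG$-relation} if $\mcG$ permutes its classes. It is \textit{proper} if the boundary of some Fatou component is not contained in a class. We call $f$ \textit{$\mcG$-primitive} if equality is the only proper preserved $\mcG$-relation.

\begin{thm}\label{T1}
Let $f$ be a TCE map whose Julia set $K$ is connected and is not the sphere. Then there is a $\mcG$-symmetric balanced form $\mcE$ on $K$. The relation $\mcJ_\mcE$ is a proper preserved $\mcG$-relation, and its one-point classes form a dense $G_\delta$ subset of $K$.
\end{thm}

\begin{thm}\label{T2}
Let $f$ be as in Theorem \ref{T1}. Any two non-degenerate balanced forms on $K$ have the same factor and the same domain. If $f$ is $\mcG$-primitive, then $K$ carries a non-degenerate $\mcG$-symmetric balanced form, which is unique up to a constant multiple.
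\end{thm}

We say that $f$ is \textit{renormalizable} if some continuum $E\subsetneq K$ contains a critical point, does not separate the sphere, and is a component of $f^{-p}(E)$ for some $p\geq1$.

\begin{thm}\label{T3}
Suppose that $R_\lambda$ is a non-renormalizable TCE map, that its Julia set is connected, and that its Fatou set is the basin of $\infty$. Then its Julia set carries a non-degenerate balanced form invariant under $z\mapsto e^{2\pi i/(m+n)}z$, unique up to a constant multiple. If every prime factor of $m+n$ divides $n$, uniqueness holds without the symmetry requirement.

Parameters that satisfy these hypotheses, and for which a critical orbit is dense in the Julia set, are dense in the bifurcation locus of the family.
\end{thm}

We add three comments on the scope of these results.
\vspace{0.15cm}

1. The Julia set need not be finitely ramified, and no symmetry is needed in Theorems \ref{T1} and \ref{T2}. To our knowledge these are the first balanced diffusions on Julia sets with recurrent critical points.

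2. Some hypothesis is needed for non-degeneracy. By \cite[Section 4]{CHQSS}, there are hyperbolic maps $R_\lambda$ whose Julia sets carry no invariant form. We do not decide which non-primitive maps have a non-degenerate form. In particular, the cases that \cite{CHQSS} settles with Sabot's inequalities are not recovered here.

3. Existence needs much less than \eqref{tce}. Theorem \ref{general} assumes no rate of shrinking, and gives a necessary and sufficient condition for primitive maps. Our uniqueness proof does use \eqref{tce}.
\vspace{0.15cm}

Several ingredients are borrowed. We sum discrete energies over all scales and let the weights approach a critical exponent, as in the Patterson-Sullivan construction \cite{Pa,Su} and the Bourgain-Brezis-Mironescu formula \cite{BBM}. The limit is a $\Gamma$-limit, as in \cite{KS}. Related exponents for hyperbolic maps are studied in \cite{PT}. Sorting values is the scalar case of Almgren's multiple-valued functions \cite{Al}. Subtracting one form from another is the device of \cite{BBKT}, and working along a sparse set of good scales recalls \cite{HK}. Two further points drive the proofs. Sorting transfers oscillation bounds through a branched cover at a cost linear in the degree. Also, almost every level set of a function of finite energy is totally disconnected, which turns locally defined functions into global ones.

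Section 2 collects the dynamical facts that we need. Section 3 proves Theorems \ref{T1} and \ref{T2} and describes the Laplacian. Section 4 gives a criterion for primitivity and proves Theorem \ref{T3}.

Distances, derivatives and areas are spherical, and $C$ denotes a constant that may change from line to line.

\section{A review of Collet-Eckmann maps}
A \textit{pull-back of order $k$} of a disc $B(z,r)$, $z\in K$, is a component of $f^{-k}(B(z,r))$. We quote the following facts.

\begin{proposition}\label{known}
Let $f$ be a TCE map.

(a). \textup{(\cite{PRS,PR})} There are $r_1>0$ and $D,P\geq1$ with the following property. Every $x\in K$ has a sequence of \emph{good times} $k_1<k_2<\cdots$ with $k_i\leq Pi$, such that $f^{k_i}$ has degree at most $D$ on the pull-back of $B(f^{k_i}(x),r_1)$ of order $k_i$ that contains $x$.

(b). \textup{(\cite{PR})} If $K$ is not the sphere, its upper box dimension is less than $2$.

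(c). \textup{(\cite{Mi})} If $K$ is connected, it is locally connected.
\end{proposition}

In the rest of this section and in Section 3 we assume the following, which the maps of Theorem \ref{T1} satisfy.
\vspace{0.15cm}

(S). \textit{$K$ is connected, locally connected and not the sphere. For some $r_0>0$, the pull-backs of order $k$ of discs of radius $r_0$ have diameters tending to $0$ uniformly as $k\to\infty$.}

\begin{lemma}\label{degree}
Given $\delta,\eps>0$, there are $r>0$ and $C$ such that every pull-back of any order $k\geq0$ of a disc of radius at most $r$ is simply connected, has diameter less than $\delta$, and is mapped by $f^k$ with degree at most $D_k:=Ce^{\eps k}$.
\end{lemma}
\begin{proof}
The diameter bound follows from (S) for large $k$, and by decreasing $r$ for the remaining $k$. Fix a large integer $M$. Critical points in $K$ are not periodic. So we may decrease $\delta$ until a set of diameter less than $\delta$ that meets $K$ contains at most one critical point $c$, this point lies in $K$, and the set misses $f(c),\dots,f^M(c)$.

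By the Riemann-Hurwitz formula and induction, all the pull-backs are simply connected, and a step of $f$ is univalent unless it involves a critical point. Each critical point is involved at most once in $M$ consecutive steps. The degree is thus at most $d^{(2d-2)(k/M+1)}$.
\end{proof}

From now on, open sets are relatively open subsets of $K$. Let $\mu$ be the measure of maximal entropy. It has full support and is $\mcG$-invariant. Let $O$ be connected and open, and let $O'$ be a component of $f^{-k}(O)$. Then $O'$ is open, and every point of $O$ has the same number $D$ of preimages in $O'$, counted with multiplicity. We call $D$ the \textit{degree} of $O'$. For a bounded $u\in C(O')$, sorting its values on these preimages gives $u^{(1)}\leq\dots\leq u^{(D)}$ in $C(O)$, and
\begin{equation}\label{balance}
d^k\int_{O'}u\,d\mu=\int_O\sum_{i=1}^Du^{(i)}\,d\mu.
\end{equation}

\begin{lemma}\label{sort}
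In this situation, let $A\subset O$ be connected and open, and let $A'\subset O'$ be a component of $f^{-k}(A)$. Then $(\osc_{A'}u)^2\leq D\sum_i(\osc_Au^{(i)})^2$.
\end{lemma}
\begin{proof}
The interval $u(A')$ is covered by the $D$ intervals $u^{(i)}(A)$. Apply the Cauchy-Schwarz inequality.
\end{proof}

A \textit{cover} is a finite family $\mcU$ of non-empty connected open sets with union $K$. The components of $f^{-k}(U)$, $U\in\mcU$, are the \textit{cells of level $k$}. They form a family $\mcU_k$, in which cells coming from different $U$ are counted separately. There are at most $Cd^k$ of them, and each has measure at least $C^{-1}d^{-k}$.

A cover is \textit{$\eps$-fine} if each $U$ comes with connected open sets $U^+\supset\overline U$ and $U^{++}\supset\overline{U^+}$ such that $U^{++}\neq K$ and $U^{++}$ lies in a disc of radius $r/2$ centered on $K$. Here $r\leq r_0$ is given by Lemma \ref{degree} for $\eps$ and a small $\delta$. By local connectivity, every cover has a $\mcG$-invariant $\eps$-fine refinement.

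For a cell $W$ over $U$, let $W^+$ and $W^{++}$ be the components of $f^{-k}(U^+)$ and $f^{-k}(U^{++})$ that contain $W$. For fixed $U$ and $k$, the sets $W^+$ are equal or disjoint, and each arises from at most $D_k$ cells. The same holds for $W^{++}$. By (S) and the Lebesgue number lemma, there is $k_0$ such that
\begin{equation}\label{nest}
\text{every cell of level at least $k+k_0$ lies in a cell of level $k$.}
\end{equation}

\begin{lemma}\label{diam}
For an $\eps$-fine cover, $\sum_{W\in\mcU_k}(\diam W)^2\leq CD_k^2\area(N_k)$, where $N_k$ is the union of the pull-backs of order $k$ of discs of radius $r_0$.
\end{lemma}
\begin{proof}
Let $U\subset B(z,r/2)$, and let $\widetilde W$ be a pull-back of $B(z,r)$ of order $k$. For $r/2<t<r$, let $\ell(t)$ be the length of $\widetilde W\cap f^{-k}(\partial B(z,t))$. A cell $W\subset\widetilde W$ over $U$ lies in a small simply connected pull-back of $B(z,t)$, so $\diam W\leq\ell(t)$. The Cauchy-Schwarz inequality gives $\int_{r/2}^r\ell(t)^2dt\leq CD_k\area(\widetilde W)$. There are at most $D_k$ such cells in $\widetilde W$, and distinct $\widetilde W$ are disjoint.
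\end{proof}

We call $u\in C(K)$ \textit{tame} if, for some $\eps$-fine cover and some $s>e^{4\eps}$,
\begin{equation}\label{tame}
\sum_{W\in\mcU_k}(\osc_Wu)^2\leq CD_k^2s^{-k}\quad\text{for all }k.
\end{equation}

\begin{lemma}\label{level}
If $u$ is tame, then $\{u=t\}$ is totally disconnected for almost every $t\in\mathbb R$.
\end{lemma}
\begin{proof}
Let $\ell_k(t)$ be the sum of $\diam W$ over the cells $W\in\mcU_k$ with $t\in u(W)$. By Lemma \ref{diam},
\[\int\ell_k(t)\,dt=\sum_{W\in\mcU_k}\osc_Wu\cdot\diam W\leq CD_k^2s^{-k/2}\to0.\]
So $\liminf_k\ell_k(t)=0$ for almost every $t$, and then $\{u=t\}$ has zero length.
\end{proof}

Given a cover, an open set $O$ and a bounded $u\in C(O)$, define
\[\mcD_k(u;O)=d^k\sum_{W\in\mcU_k,\ W\subset O}\int_W(u-u_W)^2d\mu,\qquad\mcD_k(u)=\mcD_k(u;K),\]
where $u_W$ is the $\mu$-average of $u$ over $W$. This quadratic form does not increase when $u$ is composed with a $1$-Lipschitz map. The same is true for vector-valued $u$, summing over the coordinates. If the cover is refined, $\mcD_k$ increases by at most a constant factor. For an $\eps$-fine cover, \eqref{balance} gives
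\begin{equation}\label{Dosc}
\mcD_k(u)\leq D_k\sum_{W\in\mcU_k}(\osc_Wu)^2.
\end{equation}

\begin{definition}
The map $f$ is \emph{thin} if $\mcD_k(u)$ decays exponentially in $k$ for some cover and some non-constant $u\in C(K)$.
\end{definition}

\begin{proposition}\label{TCEthin}
The maps of Theorem \ref{T1} are thin.
\end{proposition}
\begin{proof}
By \eqref{tce} and Proposition \ref{known} (b), $\area(N_k)\leq Ce^{-ak}$ for some $a>0$. Take an $\eps$-fine cover with $3\eps<a$. By \eqref{Dosc} and Lemma \ref{diam}, every Lipschitz function satisfies $\mcD_k(u)\leq CD_k^3e^{-ak}$.
\end{proof}

\section{Existence and uniqueness of balanced forms}
We prove the following more general form of the existence statements.

\begin{theorem}\label{general}
Assume \textup{(S)}. If $f$ is thin, the conclusions of Theorem \ref{T1} hold. If $K$ carries a non-degenerate balanced form, then $f$ is thin. In particular, a $\mcG$-primitive map has a non-degenerate balanced form if and only if it is thin.
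\end{theorem}

\subsection{Preserved relations}
Applying (B3) to the positive and negative parts of $u-t$ shows that truncation decreases energy. Hence the domain of a balanced form is closed under maxima and minima.

\begin{lemma}\label{relation}
For a balanced form $\mcE$, the relation $\mcJ_\mcE$ is preserved. If $\mcF$ contains a non-constant tame function, then $\mcJ_\mcE$ is proper, and its one-point classes form a dense $G_\delta$.
\end{lemma}
\begin{proof}
The relation is clearly closed. Suppose a class $E$ is the disjoint union of non-empty compact sets $E_1,E_2$. Choose an open $O\supset E_1$ with $\overline O\cap E_2=\emptyset$. Each point of $\partial O$ is separated from $E$ by a function in $\mcF$. By compactness and the lattice operations, some $u\in\mcF$ equals $1$ on $E$ and vanishes near $\partial O$. By (B3), $u1_O\in\mcF$. This function separates $E_1$ from $E_2$, a contradiction. So classes are connected.

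By (B4), $u\circ f\in\mcF$ whenever $u\in\mcF$, so $f$ maps each class into a class. Let $E'$ be a component of the preimage of a class $E$, and let $u\in\mcF$. Each $u^{(i)}$ belongs to $\mcF$ and so is constant on $E$. Thus $u$ takes finitely many values on $E'$, and is constant there. So $E'$ lies in a class. That class is connected and maps into $E$, so it equals $E'$.

Now let $u\in\mcF$ be non-constant and tame. Classes inside a totally disconnected level set of $u$ are points, so one-point classes exist by Lemma \ref{level}. Their iterated preimages are one-point classes and are dense. The one-point classes of a closed relation form a $G_\delta$.

Suppose finally that $\mcJ_\mcE$ is not proper. Then $u$ extends continuously to the sphere as a constant on each Fatou component. For all but countably many $t\in(\min u,\max u)$, the level set of this extension lies in $K$ and separates the sphere. A compact totally disconnected set cannot do so. This contradicts Lemma \ref{level}.
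\end{proof}

\subsection{Proof of existence}
Let $f$ be thin, so that $\mcD_k(u)=O(s_0^{-k})$ for some cover, some non-constant $u$ and some $s_0>1$. Fix $s\in(1,s_0)$ and $\eps>0$ with $e^{4\eps}<s$. Replace the cover by a $\mcG$-invariant $\eps$-fine refinement $\mcU$.

A \textit{weight} is a sequence $w=(w_k)_{k\geq0}$ with $w_0=1$ and $s\leq w_{k+1}/w_k\leq d^2+1$. Put $\mcE_w(u;O)=\sum_kw_k\mcD_k(u;O)$ and $\mcE_w(u)=\mcE_w(u;K)$. Let $\Lambda(w)$ and $\rho(w)$ be the best constants in
\[(\osc_Uu)^2\leq\Lambda(w)\,\mcE_w(u;U^+)\quad(U\in\mcU),\qquad(\osc_Ku)^2\leq\rho(w)\,\mcE_w(u).\]
The first inequality is required for all bounded $u\in C(U^+)$ of finite energy, and the second for all $u\in C(K)$ of finite energy. In this subsection, constants do not depend on $w$.

\begin{lemma}\label{pull}
Let $O$ be connected and open, and let $O'$ be a component of $f^{-k}(O)$. For bounded $u\in C(O')$ and $l\geq0$,
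\[\sum_i\mcD_l(u^{(i)};O)\leq\mcD_{l+k}(u;O').\]
Consequently $\sum_i\mcE_w(u^{(i)};O)\leq s^{-k}\mcE_w(u;O')$.
\end{lemma}
\begin{proof}
Let $W\subset O$ be a cell of level $l$. Its preimage in $O'$ is a disjoint union of cells $W'$ of level $l+k$. Define $\bar u=u_{W'}$ on each of them. The sorted functions $\bar u^{(i)}$ are constant on $W$. Sorting is $1$-Lipschitz for the Euclidean norm, so \eqref{balance} gives
\[d^l\sum_i\int_W(u^{(i)}-\bar u^{(i)})^2d\mu\leq d^{l+k}\sum_{W'}\int_{W'}(u-u_{W'})^2d\mu.\]
Replacing the constants $\bar u^{(i)}$ by averages only decreases the left side.
\end{proof}

\begin{lemma}\label{morrey}
(a). We have $\rho(w)\leq C\Lambda(w)$ and $\Lambda(w)\leq C$. If $\sum_kt^k\mcD_k(u)<\infty$ for a non-constant $u$, then $t\leq d^2$.

(b). For every open $O$, every bounded $u\in C(O)$ of finite energy and every $k\geq0$,
\[\sum_{W\in\mcU_k,\ W^+\subset O}(\osc_Wu)^2\leq CD_k^2s^{-k}\Lambda(w)\,\mcE_w(u;O).\]
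\end{lemma}
\begin{proof}
(a). The first inequality holds because $K$ is connected. Let $t>1$ and $H=\sum_lt^l\mcD_l(u;U^+)$. Let $k=l_0k_0$ be so large that all cells of level at least $k$ that meet $U$ lie in $U^+$. Given $x\in U$ and $N>l_0$, use \eqref{nest} to find cells $x\in W_N\subset\dots\subset W_{l_0}$, with $W_l$ of level $lk_0$. Then
\[|u_{W_{l+1}}-u_{W_l}|^2\leq\frac1{\mu(W_{l+1})}\int_{W_l}(u-u_{W_l})^2d\mu\leq Ct^{-lk_0}H.\]
Letting $N\to\infty$, we find that $u(x)$ is within $C_tt^{-k/2}H^{1/2}$ of the average of $u$ over some cell of level $k$. Since $u(U)$ is an interval and there are at most $Cd^k$ cells,
\[\osc_Uu\leq C_td^kt^{-k/2}H^{1/2}.\]
Taking $t=s$ and a fixed $k$ gives $\Lambda(w)\leq C$. Letting $k\to\infty$ gives the last assertion.

(b). Lemmas \ref{sort} and \ref{pull} give $(\osc_Wu)^2\leq D_k\Lambda(w)s^{-k}\mcE_w(u;W^+)$. Now sum over $W$.
\end{proof}

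Part (b) gives equicontinuity if we normalize by $\Lambda(w)$. A non-trivial limit on $K$ requires normalizing by $\rho(w)$. The key step is that the two constants are comparable.

\begin{proposition}\label{localglobal}
$\Lambda(w)\leq C\rho(w)$.
\end{proposition}
\begin{proof}
We may assume $\Lambda(w)>0$. Choose $U$ and $u\in C(U^+)$ with $\osc_Uu=1$ and $\mcE_w(u;U^+)\leq2/\Lambda(w)$. Let $\delta>0$ be the minimum of $\dist(U',K\setminus U'^+)$ over $U'\in\mcU$. Let $\mathcal W$ consist of the cells of level $k$ that meet the $\delta/2$-neighborhood of $U$. For large $k$ they satisfy $W^+\subset U^+$. For $h\in(0,1)$ and $t\in\mathbb R$ put
\[\ell(t)=\sum\big\{\diam W:\ W\in\mathcal W,\ \dist(t,u(W))\leq h\big\}.\]
By Lemmas \ref{diam} and \ref{morrey} (b),
\[\int\ell(t)\,dt\leq\sum_{W\in\mathcal W}(\osc_Wu+2h)\diam W\leq CD_k^2s^{-k/2}+Chd^k.\]
Fix $k$ and then $h$, independently of $w$, so that this is less than $\delta/4$. Since $u(U)$ is an interval of length $1$, there is $z\in U$ such that $t=u(z)$ satisfies $\ell(t)<\delta/4$.

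Let $V$ be the component containing $z$ of the union of the cells counted in $\ell(t)$. Then $\diam V<\delta/4$. If a cell of level $k$ meets $\overline V$ and contains a point where $|u-t|\leq h$, it is counted in $\ell(t)$ and so lies in $V$. Hence $|u-t|>h$ on $\partial V$, and
\[\varphi=(h-|u-t|)_+1_V\]
is a continuous function on $K$ with oscillation $h$.

By \eqref{nest}, every cell of level $l\geq k+k_0$ that meets $\{\varphi>0\}$ lies in $V$. So $\mcD_l(\varphi)\leq\mcD_l(u;U^+)$ for these $l$. The remaining levels contribute at most $C$ to $\mcE_w(\varphi)$. Since $\Lambda(w)\leq C$, we get $\mcE_w(\varphi)\leq C/\Lambda(w)$, and so $\rho(w)\geq h^2\Lambda(w)/C$.
\end{proof}

Combining the last two results,
\begin{equation}\label{apriori}
\sum_{W\in\mcU_k}(\osc_Wu)^2\leq CD_k^2s^{-k}\rho(w)\,\mcE_w(u)\quad\text{whenever }\mcE_w(u)<\infty.
\end{equation}
In particular, the functions with $\rho(w)\mcE_w(u)\leq2$ form an equicontinuous family, uniformly over all weights with $\rho(w)>0$. We now define
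\begin{equation}\label{eta}
\eta=\sup\Big\{t:\ \sum_kt^k\mcD_k(u)<\infty\text{ for some non-constant }u\in C(K)\Big\}\in[s_0,d^2].
\end{equation}

\begin{lemma}\label{weights}
There are weights $w^j$ such that $|w^j_{k+1}/w^j_k-\eta|\leq1/j$ for all $k$, and $0<\rho(w^j)\leq1/j$, for all large $j$.
\end{lemma}
\begin{proof}
Consider the weight whose ratio is $\eta+1/j$ for $k<N$ and $\eta-1/j$ for $k\geq N$. Its constant $\rho$ is positive by \eqref{eta}. Suppose that $\rho>1/j$ for every $N$. Then there are functions $u_N$ with minimum $0$, maximum $1$ and energy at most $j$. They are equicontinuous, by \eqref{apriori} and Lemma \ref{morrey} (a). A uniform limit $u$ of a subsequence is non-constant and satisfies $\sum_k(\eta+1/j)^k\mcD_k(u)\leq j$. This contradicts \eqref{eta}.
\end{proof}

Put $\mcE_j=\rho(w^j)\mcE_{w^j}$. Passing to a subsequence, we may assume that $\mcE_j$ $\Gamma$-converges on $C(K)$ to a lower semicontinuous quadratic form $\mcE$ \cite[Chapters 6, 8 and 11]{DM}. Thus $\mcE(u)\leq\liminf\mcE_j(u_j)$ whenever $u_j\to u$ uniformly, and every $u$ has a \textit{recovery sequence} $u_j\to u$ with $\mcE_j(u_j)\to\mcE(u)$. Since $\rho(w^j)\to0$,
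\begin{equation}\label{low}
\text{any fixed finite set of levels contributes $o(1)$ to $\mcE_j(u_j)$ if $u_j$ is bounded.}
\end{equation}

\begin{proposition}\label{limit}
$\mcE$ is a $\mcG$-symmetric balanced form with factor $\eta$, and every function in its domain is tame.
\end{proposition}
\begin{proof}
Each $\mcD_k$ is $\mcG$-symmetric, hence so is $\mcE$. Passing to the limit in \eqref{apriori} gives tameness and (B2). There are $u_j$ with minimum $0$, maximum $1$ and $\mcE_j(u_j)\leq2$. A subsequence converges uniformly, which gives (B1).

\textit{Proof of (B3).} Let $uv=0$. For $\tau>0$ put $T(t)=\mathrm{sgn}(t)(|t|-\tau)_+$. The compact sets $A=\{|u|\geq\tau/2\}$ and $B=\{|v|\geq\tau/2\}$ are disjoint, so no cell of high level meets both. By \eqref{low}, $\mcE_j(a_j+b_j)=\mcE_j(a_j)+\mcE_j(b_j)+o(1)$ for bounded sequences $a_j,b_j$ supported in $A,B$ respectively.

Applying $T$ to a recovery sequence for $u+v$ gives, for large $j$, a sum of this kind. Hence $\mcE(Tu)+\mcE(Tv)\leq\mcE(u+v)$. Applying $T$ to recovery sequences for $u$ and $v$ and adding gives $\mcE(Tu+Tv)\leq\mcE(u)+\mcE(v)$. Let $\tau\to0$ and use lower semicontinuity.

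\textit{Proof of (B4).} Lemma \ref{pull} gives $(\eta-1/j)\sum_i\mcE_j(v^{(i)})\leq\mcE_j(v)$ for all $v$. Applying this to a recovery sequence for $u$ yields $\eta\sum_i\mcE(u^{(i)})\leq\mcE(u)$.

For the converse, assume that all $u^{(i)}\in\mcF$, and take recovery sequences $a^i_j\to u^{(i)}$. Let $\Pi$ be the nearest point projection of $\mathbb R^d$ onto the cone $\{p_1\leq\dots\leq p_d\}$. It is $1$-Lipschitz. If $p=\Pi(z)$ and $p_i<p_{i+1}$, then moving one coordinate at a time shows that $z_i\leq p_i<p_{i+1}\leq z_{i+1}$. So $z_i\geq z_{i+1}$ forces $p_i=p_{i+1}$. Fix $\tau>0$ and set
\[(b^1_j,\dots,b^d_j)=\Pi(a^1_j-\tau,\ a^2_j-2\tau,\ \dots,\ a^d_j-d\tau).\]
For large $j$ we have $b^i_j=b^{i'}_j$ wherever $|u^{(i)}-u^{(i')}|\leq\tau/2$. We may therefore define
\[u_j(x)=b^i_j(f(x))\quad\text{for any $i$ with }|u(x)-u^{(i)}(f(x))|\leq\tau/4.\]
One index works near any given point, so $u_j$ is continuous. The $u_j$ converge uniformly to a function $u_\tau$ with $\|u_\tau-u\|_\infty\leq C\tau$.

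Let $k$ be so large that $u$ and all $u^{(i)}\circ f$ oscillate by at most $\tau/8$ on cells of level $k+1$. Given $W\in\mcU_k$, pick $y\in W$ and list its preimages $x_1,\dots,x_d$, with multiplicity, so that $u(x_i)=u^{(i)}(y)$. On the component of $f^{-1}(W)$ that contains $x_i$ we have $u_j=b^i_j\circ f$. The degree of a component over $W$ is the number of indices $i$ that it receives. So \eqref{balance} gives
\[\mcD_{k+1}(u_j)=\sum_i\mcD_k(b^i_j)\leq\sum_i\mcD_k(a^i_j).\]
By \eqref{low}, $\mcE_j(u_j)\leq(\eta+1/j)\sum_i\mcE_j(a^i_j)+o(1)$. Hence $\mcE(u_\tau)\leq\eta\sum_i\mcE(u^{(i)})$. Let $\tau\to0$.
\end{proof}

Proposition \ref{limit} and Lemma \ref{relation} prove the first assertion of Theorem \ref{general}. With Proposition \ref{TCEthin}, this proves Theorem \ref{T1} and the existence statement of Theorem \ref{T2}.

\subsection{Proof of uniqueness}
Let $\mcE$ be any non-degenerate balanced form, with factor $\eta$. It is a strongly local regular Dirichlet form on $L^2(K,\mu)$. Its energy measures are determined by
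\begin{equation}\label{measure}
\int\phi\,d\Gamma(u)=\mcE(u,u\phi)-\tfrac12\mcE(u^2,\phi),\qquad u,\phi\in\mcF.
\end{equation}
They obey the chain and product rules, $\Gamma(u)(K)=\mcE(u)$, and $\Gamma(u)=\Gamma(v)$ on $\{u=v\}$; see \cite{FOT}. In particular, sorting finitely many functions does not change the sum of their energy measures. Let $\mcF(O)$ be the space of bounded functions on $O$ that agree locally with members of $\mcF$. Partitions of unity show that $\mcF(K)=\mcF$.

\begin{lemma}\label{scaling}
Let $O$ be connected and open, let $O'$ be a component of $f^{-k}(O)$, and let $u\in\mcF(O')$. Then $u^{(i)}\in\mcF(O)$ for all $i$, and $(f^k)_*\Gamma(u)=\eta^k\sum_i\Gamma(u^{(i)})$ on $O$.
\end{lemma}
\begin{proof}
First let $O=K$ and $k=1$. We may assume $u>0$. For $\phi\in\mcF$ and small $t$, the sorted functions of $u(1+t\phi\circ f)$ are $u^{(i)}(1+t\phi)$, and those of $u^2+t\phi\circ f$ are $(u^{(i)})^2+t\phi$. Apply (B4) to both, differentiate at $t=0$, and use \eqref{measure}. This proves the claim. Iterating and sorting gives the case $O=K$ for every $k$.

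In general, take $\psi\in\mcF$ supported in $O$ and equal to $1$ near a given point. Apply the global case to $(u+C)(\psi\circ f^k)1_{O'}$, where $u+C>0$. Near the given point, its sorted functions are zeros followed by the $u^{(i)}+C$.
\end{proof}

Given an $\eps$-fine cover, let $\Lambda(\mcE)$ be the best constant in
\[(\osc_{U^+}v)^2\leq\Lambda(\mcE)\,\Gamma(v)(U^{++}),\qquad U\in\mcU,\ v\in\mcF(U^{++}).\]

\begin{lemma}\label{poincare}
$\Lambda(\mcE)$ is finite. If $W\in\mcU_k$ and $W^{++}$ has degree $D'$, then
\begin{equation}\label{cellPI}
(\osc_{W^+}u)^2\leq D'\Lambda(\mcE)\eta^{-k}\,\Gamma(u)(W^{++}),\qquad u\in\mcF.
\end{equation}
Every $u\in\mcF$ is tame, and $\mcD_k(u)\leq CD_k^3\eta^{-k}\mcE(u)$.
\end{lemma}
\begin{proof}
Take $\psi\in\mcF$ with $0\leq\psi\leq1$, supported in $U^{++}$ and equal to $1$ near $\overline{U^+}$. If $a>\Gamma(v)(U^{++})^{1/2}$, then $\mcE(\psi\sin(v/a))\leq2\mcE(\psi)+2$. By (B2), we can cover $\overline{U^+}$ by $N$ connected sets, independent of $v$ and $a$, on which $\psi=1$ and $\sin(v/a)$ oscillates by less than $1$. On each of them $v$ oscillates by at most $2\pi a$. Since $U^+$ is connected, $\osc_{U^+}v\leq2\pi Na$. So $\Lambda(\mcE)<\infty$.

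Lemmas \ref{sort} and \ref{scaling} give \eqref{cellPI}. Summing over the cells gives \eqref{tame} with $s=\eta$ and a constant proportional to $\mcE(u)$. We may choose $\eps$ with $e^{4\eps}<\eta$, so $u$ is tame. The last bound follows from \eqref{Dosc}.
\end{proof}

The last bound shows that $f$ is thin, and completes the proof of Theorem \ref{general}.

For the rest of this subsection $f$ is a TCE map. We may assume $r_1\leq r_0$ in Proposition \ref{known} (a). Fix an $\eps$-fine cover with $\diam U^{++}<r_1$ for all $U$. Good times vary from point to point, so we must use cells of many levels at once.

\begin{lemma}\label{vitali}
There is a constant $M$ with the following property. For every finite measure $\nu$ on $K$ that dominates a positive multiple of $\mu$, and every $N$, there are finitely many cells $W_a$ of levels $k_a\geq N$ that cover $K$, such that each $W_a^{++}$ has degree at most $D$ and
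\[\sum_a\nu(W_a^{++})\leq M\nu(K).\]
\end{lemma}
\begin{proof}
Let $B_k(x,r)$ be the component of $K\cap f^{-k}(B(f^k(x),r))$ that contains $x$. Choose $r_2$ so that $K\cap B(z,2r_2)$ lies in a member of $\mcU$ for every $z\in K$. Then for each $x$ and $k$ there is a cell $W\in\mcU_k$ with
\begin{equation}\label{sandwich}
B_k(x,2r_2)\subset W\subset W^{++}\subset B_k(x,r_1).
\end{equation}
By Lemma \ref{degree}, choose $r_3<\min\{r_1,r_2\}$ so that all pull-backs of discs of radius $r_3$ have diameter less than $r_2$. Considering images under $f^k$, we see that
\begin{equation}\label{engulf}
k'\geq k,\quad B_{k'}(x',r_3)\cap B_k(x,r_3)\neq\emptyset\quad\Longrightarrow\quad B_{k'}(x',r_3)\subset B_k(x,2r_2).
\end{equation}
By (S), there is $q$ such that $B_{k+q}(x,r_1)\subset B_k(x,r_3)$ for all $x$ and $k$. Put $M=d^{2Pq}$.

Fix $x$ and let $\alpha_k=\nu(B_k(x,r_1))$. By \eqref{sandwich}, $\alpha_k\geq c\,d^{-k}$ with $c=c(\nu)>0$. The ratios $\alpha_k/\alpha_{k+q}$ are at least $1$, and their product over $k<L$ is $O(d^{qL})$. So at most $L/(2P)+O(1)$ of them exceed $M$. At least $L/P-O(1)$ of the times $k<L$ are good. Hence there is a good time $k(x)\geq N$ with
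\[\nu(B_{k(x)}(x,r_1))\leq M\nu(B_{k(x)}(x,r_3)).\]
Finitely many of the sets $B_{k(x)}(x,r_3)$ cover $K$. Go through them in order of increasing $k(x)$, keeping each one that is disjoint from those already kept. By \eqref{engulf}, the cells that \eqref{sandwich} assigns to the kept sets cover $K$. Their degree and measure bounds follow from \eqref{sandwich} and disjointness.
\end{proof}

\begin{proposition}\label{compare}
Any two non-degenerate balanced forms $\mcE_1,\mcE_2$ have the same factor, and $\mcE_2\leq C\Lambda(\mcE_1)\mcE_1$ on $C(K)$, where $C$ does not depend on $\mcE_1$.
\end{proposition}
\begin{proof}
Suppose first that the factors satisfy $\eta_2\leq\eta_1$. Let $u\in\mcF_1$, and apply Lemma \ref{vitali} to $\nu=\Gamma_1(u)+\tau\mu$, where $\tau>0$.

For each $U$, fix $\psi_U\in\mcF_2$ with values in $[0,1]$, equal to $1$ on $U$ and supported in $U^+$. If $W_a$ lies over $U$, put $\psi_a=(\psi_U\circ f^{k_a})1_{W_a^+}$ and $\omega_a=\osc_{W_a^+}u$. By Lemma \ref{scaling} and \eqref{cellPI},
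\[\mcE_2(\psi_a)\leq C\eta_2^{k_a},\qquad\omega_a^2\leq D\Lambda(\mcE_1)\eta_1^{-k_a}\nu(W_a^{++}).\]
Define $h_a=\sup_{W_a^+}u-\omega_a\psi_a$ on $W_a^+$, and
\[v(x)=\min\{h_a(x):\ x\in W_a^+\}.\]
We have $h_a\leq u$ on $W_a$, and $h_a\geq u$ off the support of $\psi_a$. The $W_a$ cover $K$. So near any point $x$, the function $v$ is the minimum of those $h_a$ for which $x$ lies in the support of $\psi_a$. It follows that $v\in\mcF_2$ and $\Gamma_2(v)\leq\sum_a\omega_a^2\Gamma_2(\psi_a)$. Therefore
\[\mcE_2(v)\leq C\Lambda(\mcE_1)(\eta_2/\eta_1)^N(\mcE_1(u)+\tau).\]
Also $\|v-u\|_\infty\leq\max_a\omega_a$, which tends to $0$ as $N\to\infty$.

If $\eta_2<\eta_1$, lower semicontinuity gives $\mcE_2(u)=0$ for every $u\in\mcF_1$. By (B2) all such $u$ are constant, which is false. By symmetry $\eta_1=\eta_2$. Letting $N\to\infty$ and then $\tau\to0$ gives the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
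Only uniqueness remains. Let $f$ be $\mcG$-primitive, and let $\mcE,\mcE'$ be non-degenerate $\mcG$-symmetric balanced forms. They have a common factor and a common domain $\mcF$, and they are comparable. Let $t_*$ be the infimum of $\mcE'(u)/\mcE(u)$ over non-constant $u\in\mcF$. Put $\mcE_*=\mcE'-t_*\mcE$ and $\Gamma_*=\Gamma'-t_*\Gamma$ on $\mcF$. We will show that $\mcE_*=0$.

A sequence that converges uniformly and has bounded energy converges weakly in the Hilbert space $\mcF$. Continuous non-negative quadratic forms on $\mcF$ are lower semicontinuous along such sequences. Hence, for $\tau>0$, the form $\mcE_\tau=\mcE_*+\tau\mcE$ with domain $\mcF$ is a non-degenerate balanced form. Its energy measures are $\Gamma_*+\tau\Gamma$, so $\Gamma_*(u)\geq0$ for all $u$.
\vspace{0.15cm}

\noindent\textbf{Step 1.} \textit{The space $\mcF_0=\{u\in\mcF:\mcE_*(u)=0\}$ contains a non-constant function.}
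\vspace{0.15cm}

Since $\inf\mcE_\tau/\mcE=\tau$, Proposition \ref{compare} gives $\Lambda(\mcE_\tau)\geq1/(C\tau)$. So, along a sequence $\tau\to0$ and for a fixed $U$, there are $v_\tau\in\mcF(U^{++})$ with
\[\osc_{U^+}v_\tau=1,\qquad\Gamma_*(v_\tau)(U^{++})+\tau\,\Gamma(v_\tau)(U^{++})\leq C\tau.\]
After translation and truncation, $0\leq v_\tau\leq1$. Take $\psi\in\mcF$ supported in $U^{++}$ and equal to $1$ on an open set $O\supset\overline{U^+}$. The functions $\psi v_\tau$ are bounded in $\mcF$. A subsequence converges uniformly to some $v\in\mcF$ with $\osc_{U^+}v=1$ and $\Gamma_*(v)(O)=0$.

By Lemmas \ref{poincare} and \ref{level}, there is $z\in U^+$ such that the level set of $v$ at $t=v(z)$ is totally disconnected. So $z$ has an open neighborhood $V$ with $\overline V\subset O$ and $v\neq t$ on $\partial V$. For small $h>0$, the function $\varphi=(h-|v-t|)_+1_V$ is a non-constant member of $\mcF$. Locality of $\Gamma$ and $\Gamma'$ gives $\Gamma_*(\varphi)\leq1_V\Gamma_*(v)=0$.
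\vspace{0.15cm}

\noindent\textbf{Step 2.} \textit{$\mcF_0=\mcF$.}
\vspace{0.15cm}

Let $\mcE_0=\mcE$ on $\mcF_0$ and $\mcE_0=\infty$ elsewhere. The space $\mcF_0$ is a closed subspace of $\mcF$, and the non-negative form $\mcE_*$ satisfies the identities in (B3) and (B4) on $\mcF$. So $\mcE_0$ is a $\mcG$-symmetric balanced form, by Step 1. Its domain consists of tame functions. By Lemma \ref{relation} and primitivity, $\mcE_0$ is non-degenerate. Proposition \ref{compare} now gives $\mcF_0=\mcF$, that is, $\mcE'=t_*\mcE$.
\end{proof}

\subsection{The Laplacian}
Let $\mcE$ be a non-degenerate balanced form with factor $\eta$, and let $\Delta$ be its generator on $L^2(K,\mu)$. By (B2) its spectrum is discrete. Let $N(t)$ count the eigenvalues of $-\Delta$ in $[0,t]$.

\begin{proposition}
If $u$ is in the domain of $\Delta$, so is $u\circ f$, and $\Delta(u\circ f)=d\eta\,(\Delta u)\circ f$. Moreover,
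\[\lim_{t\to\infty}\frac{\log N(t)}{\log t}=\frac{\log d}{\log(d\eta)}.\]
\end{proposition}
\begin{proof}
For $v\in\mcF$, differentiating (B4) along $v+t\,u\circ f$ gives $\mcE(u\circ f,v)=\eta\,\mcE(u,\sum_iv^{(i)})$. With \eqref{balance}, this proves the first assertion.

Take an $\eps$-fine cover. The conditions $u_W=0$, $W\in\mcU_k$, define a subspace of codimension at most $Cd^k$. On it, Lemma \ref{poincare} gives
\[\|u\|_2^2\leq d^{-k}\mcD_k(u)\leq CD_k^3(d\eta)^{-k}\mcE(u).\]
On the other hand, fix a non-zero $\psi\in\mcF$ supported in some $U\in\mcU$. There are at least $d^k/D_k$ cells $W$ of level $k$ over $U$. The functions $(\psi\circ f^k)1_W$ have disjoint supports, and each has Rayleigh quotient $(d\eta)^k\mcE(\psi)/\|\psi\|_2^2$. Apply the min-max principle and let $\eps\to0$.
\end{proof}

Thus the image of the diffusion under $f$ is the same diffusion, run $d\eta$ times as fast.

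\section{The Julia sets of the maps $z^n+\lambda/z^m$}
We begin with a criterion for all TCE maps. A continuum is \textit{full} if it does not separate the sphere. Note that $f$ maps each class of a preserved relation onto a class.

\begin{proposition}\label{full}
Let $f$ be as in Theorem \ref{T1} and not renormalizable. A proper preserved relation whose classes are all full is the equality relation.
\end{proposition}
\begin{proof}
Call a class critical if it contains a critical point. No class equals $K$, so by hypothesis no critical class is periodic. The map $f$ is injective on every non-critical class $E$. Indeed, the full continuum $f(E)$ has arbitrarily small Jordan domain neighborhoods, and for a small one the component of the preimage containing $E$ has no critical point.

Fix a large integer $M$. Each critical class has a neighborhood disjoint from its first $M$ images. Since the relation is closed, there is a smaller neighborhood such that all classes meeting it lie in the first one. Let $O$ be the union of these smaller neighborhoods. For any class $E$, at most $(2d-2)(k/M+1)$ of the classes $E_i=f^i(E)$, $i<k$, meet $O$.

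Choose $\delta_1$ so that $f$ is injective on $B(x,\delta_1)$ for all $x\in K\setminus O$. By compactness and injectivity on non-critical classes, there is $\delta>0$ with two properties for all $x\in K\setminus O$. First, $f(B(x,\delta_1))\supset B(f(x),\delta)$. Second, if $y$ is in the class of $x$ and $f(y)\in B(f(x),\delta)$, then $y\in B(x,\delta_1)$. By Lemma \ref{degree}, cover $K$ by $N$ discs of radius at most $r_0$, all of whose pull-backs have diameter less than $\delta$.

Fix one of these discs, and let $q_i$ be the number of its pull-backs of order $k-i$ that meet $E_i$. Then $q_k\leq1$ and $q_i\leq dq_{i+1}$. If $E_i$ misses $O$, the choice of $\delta$ gives $q_i\leq q_{i+1}$. So the connected set $E$ is covered by at most $Nd^{(2d-2)(k/M+1)}$ pull-backs of order $k$. By \eqref{tce},
\[\diam E\leq CNd^{(2d-2)(k/M+1)}\theta^{-k}.\]
If $M$ was chosen large enough, the right side tends to $0$ as $k\to\infty$.
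\end{proof}

For example, a non-renormalizable TCE polynomial whose Julia set is a dendrite is primitive, because all subcontinua of its Julia set are full.

Now let $f=R_\lambda$, and let $\mcG$ be generated by multiplication by $\omega=e^{2\pi i/(m+n)}$. We have $f(\omega z)=\omega^nf(z)$. The $m+n$ critical points other than $0$ and $\infty$ are called \textit{free}, and they form one $\mcG$-orbit. Let $B$ be the Fatou component of $\infty$.

\begin{proposition}\label{mcmullen}
Suppose that $K$ is connected and the Fatou set of $R_\lambda$ is the basin of $\infty$. Then every class of a proper preserved $\mcG$-relation is full.
\end{proposition}
\begin{proof}
Suppose a class $E$ is not full. Let $\widehat E$ be its union with its bounded complementary components. It contains a point of the basin of $\infty$. As long as $0\notin\widehat E$, the maximum principle gives $f(\widehat E)\subset\widehat{f(E)}$. These filled sets are uniformly bounded, so some forward image $E_0$ of $E$ separates $0$ from $\infty$.

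A class that separates $0$ from $\infty$ is $\mcG$-invariant. Otherwise it would be disjoint from a rotated copy, and one of the two would surround the other, although $|z|$ has the same maximum on both. Its image is then invariant under the non-trivial rotation $\omega^n$. A continuum in $\mathbb C\setminus\{0\}$ with such a symmetry admits no continuous branch of $\arg z$, so it separates $0$ from $\infty$. Thus all the classes $E_k=f^k(E_0)$ are $\mcG$-invariant and separate $0$ from $\infty$. Let $G_k$ be the complementary component of $E_k$ containing $\infty$. It is simply connected and $\mcG$-invariant.

Fix $k$. Put $P_k=G_k$, and for $i<k$ let $P_i$ be the component of $f^{-1}(P_{i+1})$ containing $\infty$. By downward induction, $P_i$ is $\mcG$-invariant and contained in $G_i$. So $0\notin P_i$, and $f:P_i\to P_{i+1}$ has degree $n$. The number $q$ of free critical points in $P_i$ is $0$ or $m+n$. If $P_{i+1}$ is simply connected, the Riemann-Hurwitz formula shows that $P_i$ has $1+q$ boundary components, and there can be at most $n$. Hence $q=0$, and all $P_i$ are simply connected.

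Therefore $\partial P_0$ is a connected subset of $f^{-k}(E_k)$, and it lies in one class. Also $B\subset P_0$ and $0\notin f^k(P_0)$. Any disc centered on $\partial B$ has $0$ in its $k$-th image for all large $k$. For such $k$ it meets both $P_0$ and its complement, and so it meets $\partial P_0$. Since the relation is closed, $\partial B$ lies in one class. The boundary of any other Fatou component is a connected subset of an iterated preimage of $\partial B$, so it lies in one class too. The relation is not proper, a contradiction.
\end{proof}

\begin{proposition}\label{dense}
Every open set of parameters that meets the bifurcation locus contains a $\lambda$ such that $R_\lambda$ satisfies the hypotheses of Theorem \ref{T3} and has a critical orbit dense in its Julia set.
\end{proposition}
\begin{proof}
Take a small parameter disc meeting the bifurcation locus. On it we follow holomorphically a free critical point $c$, its image $v$, and a repelling cycle of period at least $5$. Choose $\chi>0$ so that the Lyapunov exponent of the cycle exceeds $3\chi$ throughout the disc. The iterates of $c$ do not form a normal family in $\lambda$. By Montel's theorem, $c$ lands on the cycle at some parameter $\lambda_1$, and no such relation holds identically. The orbit of $v$ then avoids the critical points. Otherwise it would escape to $\infty$ or, by symmetry, meet them infinitely often. So for some $\gamma>0$,
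\begin{equation}\label{CE}
|(R_\lambda^i)'(v)|>\gamma e^{\chi i}\quad\text{for all }i\geq0
\end{equation}
at $\lambda=\lambda_1$.

Suppose that at $\lambda_k$ inequality \eqref{CE} holds and $R^l_\lambda(c)=p$ for a point $p$ of the cycle. Let $\Sigma$ be the set of points that land on the cycle without meeting a critical point. If $\Sigma$ were finite, counting its preimages would give $d\,\#\Sigma\leq\#\Sigma+4(d-1)$, which is impossible as $\#\Sigma\geq5$. So $\Sigma$ contains a point outside the finite postcritical set, together with all iterated preimages of that point. Hence $\Sigma$ is dense in the Julia set. By topological transitivity we can choose $a\in\Sigma$ close to $p$ whose orbit is $1/k$-dense in the Julia set.

The point $a$ moves holomorphically near $\lambda_k$. Let $a_N(\lambda)$ be its $N$-th image under the local inverse of the first return map at $p$. Then $a_N\to p$ uniformly. By Hurwitz's theorem, $R_\lambda^l(c)=a_N(\lambda)$ has solutions $\lambda'_N\to\lambda_k$. At $\lambda'_N$ the orbit of $v$ stays close to the cycle except for a bounded number of steps, and these steps stay away from the critical points. So $|(R_\lambda^i)'(v)|\geq\gamma'e^{2\chi i}$ for all $i$, with $\gamma'>0$ independent of $N$. This gives \eqref{CE} for large $i$, and continuity gives it for the remaining $i$ when $N$ is large. Put $\lambda_{k+1}=\lambda'_N$ for such an $N$.

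We make the steps so small that $\lambda_k$ converges to a parameter $\lambda$ in the disc, at which the orbit of $v$ comes within $2/k$ of every point of the Julia set of $R_{\lambda_k}$, for each $k$. At $\lambda$, inequality \eqref{CE} holds in non-strict form, and by symmetry it holds for all free critical values. So the free critical points lie in $K$, and there is no parabolic cycle and no finite attracting cycle. Thus $R_\lambda$ is a Collet-Eckmann map, and hence a TCE map \cite{PR}. By \eqref{tce} it has no rotation domain, so its Fatou set is the basin of $\infty$. This basin contains no free critical point, so its components are simply connected and $K$ is connected. Julia sets are lower semicontinuous in the parameter, so the orbit of $c$ is dense in $K$.

Finally, suppose a continuum $E\subset K$ contains a critical point and is a component of $f^{-j}(E)$ for some $j\geq1$. The finitely many closed sets $g(f^i(E))$, with $g\in\mcG$ and $0\leq i<j$, cover the orbit of $c$, and hence they cover $K$. So some $f^i(E)$ has interior in $K$, and its forward images eventually equal $K$. Thus $E=K$, and $R_\lambda$ is not renormalizable.
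\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Propositions \ref{mcmullen} and \ref{full}, the map is $\mcG$-primitive, so Theorem \ref{T2} applies. If every prime factor of $m+n$ divides $n$, then $f^k(\omega z)=f^k(z)$ for some $k$. Each class $E$ of a preserved relation is a component of $f^{-k}(f^k(E))$, and therefore so is $\omega E$. Every preserved relation is then a $\mcG$-relation, and Theorem \ref{T2} applies with the trivial group. The last assertion is Proposition \ref{dense}.
\end{proof}

\end{document}
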